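\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[all,cmtip]{xy}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{thm}
\renewcommand\thesubsection{\thesection.\Alph{subsection}}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.2em}

\newcommand{\Om}{\underline{\Omega}}
\newcommand{\wO}{\widetilde{\Omega}}
\newcommand{\hO}{\widehat{\Omega}}
\newcommand{\Irr}{\mathit{Irr}}
\newcommand{\sO}{\mathscr O}
\newcommand{\sF}{\mathscr F}
\newcommand{\sG}{\mathscr G}
\newcommand{\sL}{\mathscr L}
\newcommand{\sHom}{\mathscr H\!om}
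\newcommand{\K}{\mathsf K}
\newcommand{\bC}{\mathbb C}
\newcommand{\bH}{\mathbb H}
\newcommand{\bN}{\mathbb N}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Higher log canonical singularities are higher Du~Bois}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An inequality between orders of vanishing along divisors is shown to imply that a normal complex variety has $m$-Du~Bois singularities. The strict inequality implies that it has $m$-rational singularities. For $m=0$ these are the theorems of Koll\'ar--Kov\'acs and of Elkik. The singularities need not be isolated, $\bQ$-Gorenstein, or local complete intersections, and the inequalities are sharp for every $m$.
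\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Rational and Du~Bois singularities are defined by cohomological conditions, but these conditions are seldom verified directly. Usually one checks an inequality for each divisor over the variety: log terminal singularities are rational \cite{Elk81,KMM87}, and log canonical singularities are Du~Bois \cite{KK10}. It is largely through these two theorems that the two classes enter birational geometry and moduli theory.

Their higher analogues, $m$-rational and $m$-Du~Bois singularities, were first studied for local complete intersections \cite{MOPW23,JKSY22,MP22,FL24,MP25} and then in general \cite{SVV23}. Much of the formal theory is now available without the lci hypothesis. Kov\'acs \cite{Kov25} proved the injectivity theorem conjectured in \cite{PSV24}, and a second proof was given in \cite{CDO26}. This led to splitting criteria \cite{Kov25,KLV25}. Deformations are treated in \cite{Nin26}.

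What has been missing is a counterpart of the two theorems above. In the lci case the higher conditions are detected by the minimal exponent, cf.~\cite{CDMO24}. For hypersurfaces this invariant has lower bounds in terms of discrepancies on the ambient space \cite[Cor.~D]{MP20}, \cite[Thm.~1.2]{CKM22}, and a cohomological description on a log resolution \cite{CM25}. Beyond the lci case we are not aware of any criterion in terms of discrepancies when $m\ge1$. The known examples, such as toric varieties, cones, secant varieties and determinantal varieties, were each handled by a separate computation; see \cite{SVV23} and the introduction of \cite{KPR26}.

This paper provides such a criterion. Let $X$ be a normal variety of dimension $n$ and $E$ a prime divisor over $X$. Denote by $a_p(E)$ the least order of vanishing along $E$ of a K\"ahler $p$-form on $X$, regarded as a form with logarithmic poles along $E$. Suppose for the moment that $X$ is $\bQ$-Gorenstein, let $A_X(E)$ be the log discrepancy of $E$, and put $z(E)=a_n(E)-A_X(E)$. We call $X$ \emph{$m$-log canonical} if
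\[
 a_{n-m}(E)\ \ge\ (m+1)\,z(E)
\]
for every $E$ whose center lies in $\Sing X$, and \emph{$m$-log terminal} if all these inequalities are strict. For $m=0$ the inequality reads $A_X(E)\ge0$. For an lci variety, $z(E)$ is the order of the Jacobian ideal. The definition for arbitrary normal varieties is Definition~\ref{def:main}, and it can be checked on a single resolution by Lemma~\ref{lem:one}.

\begin{thm}[= Theorem~\ref{thm:main}]\label{thm:intro}
Let $X$ be a normal variety and $m\in\bN$.
\begin{enumerate}
\item If $X$ is $m$-log terminal, then it has $m$-rational singularities.
\item If $X$ is $m$-log canonical, then it has $m$-Du~Bois singularities.
\end{enumerate}
\end{thm}

\begin{rem}
For cones over smooth hypersurfaces, of any degree and dimension, both implications are equivalences. So neither inequality can be relaxed for any $m$. In general the converses fail, and we do not obtain a characterization of the higher classes by discrepancies. There are non-lci $m$-log canonical singularities for $m\le2$, but we know none for $m\ge3$. The case $m=0$ of (ii) is deduced from \cite{KK10} and is not reproved here.
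\end{rem}

One consequence is a criterion in terms of an ordinary log canonical threshold.

\begin{cor}[cf.~Theorem~\ref{thm:lct}]\label{cor:introlct}
Let $X$ be an irreducible subvariety of codimension $c$ of a smooth variety $A$, let $\fa\subseteq\sO_A$ be the preimage of the square of the Jacobian ideal of $X$, and let $m\ge1$. If $\lct(\fa)\ge c+m$, then $X$ has $m$-Du~Bois singularities. If $\lct(\fa)>c+m$, then it has $m$-rational singularities.
\end{cor}

For $c=1$ this also follows from the bound of Cluckers, Koll\'ar and Musta\c t\u a \cite[Thm.~1.2]{CKM22}. Already for hypersurfaces, Theorem~\ref{thm:intro} is stronger than Corollary~\ref{cor:introlct}; see Remark~\ref{rem:compare}. For $m=0$, criteria in terms of the Jacobian ideal are due to de~Fernex--Docampo \cite{dFD14} and Ishii \cite{Ish13}. Here is an application to singularities that are in general neither lci nor isolated.

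\begin{cor}[= Corollary~\ref{cor:pf}]
Generic Pfaffian varieties have $1$-rational singularities. Generic determinantal varieties of square matrices have $1$-Du~Bois singularities.
\end{cor}

The second statement is contained in \cite[Thm.~A]{KPR26}, where it is proved by representation theory and mixed Hodge modules.

The proof of Theorem~\ref{thm:intro}(i) follows the pattern of Kov\'acs's proof of Elkik's theorem \cite{Kov00}. On a resolution we construct a vector bundle of rational $p$-forms that has no higher direct images and contains all logarithmic $p$-forms, and then we apply a splitting criterion. In (ii) the bundle no longer contains all logarithmic forms. When equality holds along divisors with positive dimensional centers, there is no evident morphism from the Du~Bois complex to its direct image. We get around this with the following general result, which replaces a Du~Bois complex by a sheaf of forms on a blow-up. The notation is explained in Section~\ref{sec:prelim}.

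\begin{thm}[= Theorem~\ref{thm:summand}]\label{thm:introsummand}
Let $X$ be an irreducible variety and $\Sigma\subsetneq X$ a closed subset outside of which $\Om^p_X$ has no higher cohomology. Then there is a blow-up $\rho\colon X'\to X$, with center supported in $\Sigma$, such that $\Om^p_{X,\Sigma}$ is a direct summand of $R\rho_*\wO^p_{X',\rho^{-1}\Sigma}$.
\end{thm}

The point is that $\Sigma$ may be much smaller than $\Sing X$, so that $X'$ is still singular. Combined with the injectivity theorem, this gives a characterization of pre-$m$-Du~Bois singularities, Corollary~\ref{cor:criterion}, in the spirit of the pseudo-rationality of Lipman and Teissier \cite{LT81}.

In Section~\ref{sec:prelim} we collect the results that we quote. The new classes of singularities are introduced in Section~\ref{sec:sing}, and the acyclic bundles are constructed in Section~\ref{sec:nash}. Section~\ref{sec:blowups} contains the proof of Theorem~\ref{thm:introsummand} and is independent of Sections~\ref{sec:sing} and~\ref{sec:nash}. The codimension of the singular locus is bounded in Section~\ref{sec:codim}, the main theorem is proved in Section~\ref{sec:main}, and Section~\ref{sec:app} contains the applications.

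\section{Preliminaries}\label{sec:prelim}

A \emph{variety} is a reduced separated scheme of finite type over $\bC$, and normal varieties are taken to be irreducible. Closed subsets and their preimages carry the reduced structure. We write $\Omega^p_X$ for the sheaf of K\"ahler $p$-forms and $\Omega^{[p]}_X$ for its double dual. Projective bundles parametrize quotients of rank one.

\subsection{Du~Bois complexes of pairs}

Let $\Om^p_V$ denote the $p$-th graded Du~Bois complex of a variety $V$. For a closed subset $D\subseteq V$, the complex $\Om^p_{V,D}$ is defined by the distinguished triangle
\[
 \Om^p_{V,D}\longrightarrow\Om^p_V\longrightarrow\Om^p_D\overset{+1}\longrightarrow.
\]
It is bounded and has coherent cohomology, in non-negative degrees. We put $\wO^p_V=h^0(\Om^p_V)$ and $\wO^p_{V,D}=h^0(\Om^p_{V,D})=\ker(\wO^p_V\to\wO^p_D)$. The following facts are standard; see \cite{DB81,GNPP88,HJ14}.

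\begin{prop}\label{prop:facts}
Let $V$ be a variety and let $C,D\subseteq V$ be closed subsets.
\begin{enumerate}
\item $\Om^p_{V,D}$ is contravariant for morphisms of pairs. The map $\Omega^p_V\to\Om^p_V$ is compatible with pull-back, and is an isomorphism if $V$ is smooth.
\item\label{f:snc} If $V$ is smooth and $D$ is an snc divisor, then $\Om^p_{V,D}\simeq\Omega^p_V(\log D)(-D)$.
\item\label{f:exc} If $\rho\colon V'\to V$ is proper and an isomorphism over $V\setminus D$, then $\Om^p_{V,D}\simeq R\rho_*\Om^p_{V',\rho^{-1}D}$.
\item\label{f:triple} There is a distinguished triangle $\Om^p_{V,D\cup C}\to\Om^p_{V,D}\to\Om^p_{C,C\cap D}\overset{+1}\to$.
\item\label{f:desc} If $\varepsilon\colon V_\bullet\to V$ is a proper hypercover, then $\Om^p_{V,D}\simeq R\varepsilon_*\Om^p_{V_\bullet,\varepsilon^{-1}D}$.
\end{enumerate}
\end{prop}

\subsection{Higher Du~Bois and higher rational singularities}

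For $X$ normal of dimension $n$, let $\Irr^p_X=R\sHom(\Om^{n-p}_X,\omega_X^\bullet)[-n]$. We use the terminology of \cite{SVV23,Kov25}.

\begin{defn}
A variety $X$ is \emph{pre-$m$-Du~Bois} if $h^q(\Om^p_X)=0$ for $q>0$ and $p\le m$. A normal variety $X$ is
\begin{enumerate}
\item \emph{$m$-Du~Bois} if it is pre-$m$-Du~Bois, $\wO^p_X$ is reflexive for $p\le m$, and $\codim_X\Sing X\ge2m+1$;
\item \emph{pre-$m$-rational} if $h^q(\Irr^p_X)=0$ for $q>0$ and $p\le m$;
\item \emph{$m$-rational} if it is pre-$m$-rational and $\codim_X\Sing X\ge2m+2$.
\end{enumerate}
\end{defn}

The next statement is the injectivity theorem, in the form obtained from it by local duality.

\begin{thm}[{\cite[Thm.~1.1]{Kov25}}]\label{thm:inj}
If $X$ is pre-$(m-1)$-Du~Bois, then $H^q_x(\wO^m_X)\to\bH^q_x(\Om^m_X)$ is surjective for every $q$ and every, not necessarily closed, point $x\in X$.
\end{thm}

We will also use the following results. Part (iv) is itself a consequence of Theorem~\ref{thm:inj}.

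\begin{thm}\label{thm:quoted}
Let $X$ be a normal variety.
\begin{enumerate}
\item\label{q:split} If $\sO_X\to R\pi_*\sO_Y$ has a left inverse for a resolution $\pi\colon Y\to X$, then $X$ has rational singularities \cite[Thm.~1]{Kov00}.
\item\label{q:refl} If $X$ has rational singularities, then $\wO^p_X\simeq h^0(\Irr^p_X)\simeq\Omega^{[p]}_X$ for all $p$ \cite{KS21}, \cite[Lemma~3.1]{KLV25}.
\item\label{q:db} If $X$ is pre-$m$-rational, then it is pre-$m$-Du~Bois \cite[Thm.~B]{SVV23}.
\item\label{q:klv} If $h^0(\Irr^p_X)\to\Irr^p_X$ has a left inverse for each $p\le m$, then $X$ is pre-$m$-rational \cite[Thm.~A]{KLV25}.
\end{enumerate}
\end{thm}

\section{Singularities}\label{sec:sing}

In this section $X$ is an irreducible variety of dimension $n$ with function field $K$.

\subsection{Definitions}

\begin{notation}\label{not:lattices}
Let $E$ be a prime divisor over $X$, lying on a smooth birational model $Y\to X$. Let $\xi$ be its generic point, $x\in X$ the image of $\xi$, and $t$ a uniformizer of $\sO_{Y,\xi}$. Consider the two $\sO_{Y,\xi}$-lattices
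\[
 M_E=\langle\, dg \mid g\in\sO_{X,x}\,\rangle\ \subseteq\ \Lambda_E=\Omega^1_Y(\log E)_\xi
\]
in $\Omega^1_K$. They depend only on the valuation $\ord_E$. Write $M_E^p\subseteq\Lambda_E^p\subseteq\Omega^p_K$ for their exterior powers. Let $t^{e_1},\dots,t^{e_n}$, with $0\le e_1\le\dots\le e_n$, be the elementary divisors of $M_E$ in $\Lambda_E$, and put
\[
 a_p(E)=e_1+\dots+e_p,
\]
with $a_p(E)=0$ for $p\le0$. For $0\le p\le n$ this is the largest $a$ such that $M^p_E\subseteq t^a\Lambda^p_E$. Elements of $M_E$ have no residue along $E$, so $e_n\ge1$. The number $a_n(E)-1$ is the Mather discrepancy of $E$ \cite{dFEI08}.
\end{notation}

\begin{defn}
For $r\ge1$, the \emph{$r$-th Nash ideal} $\fn_r\subseteq\sO_X$ is the sum of the images of all local homomorphisms $\varphi\colon(\Omega^n_X)^{\otimes r}\to\sO_X$. We put $z_r(E)=\frac1r\ord_E(\fn_r)$.
\end{defn}

Since $\fn_r^k\subseteq\fn_{kr}$, we have $z_{kr}\le z_r$.

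\begin{lem}\label{lem:nash}
\leavevmode
\begin{enumerate}
\item\label{n:sing} The zero set of $\fn_r$ is $\Sing X$.
\item\label{n:jac} The Jacobian ideal $\Jac_X$ is contained in $\fn_1$.
\item\label{n:disc} Let $X$ be normal. A non-zero $\varphi\colon(\Omega^n_X)^{\otimes r}\to\sO_X$ is a section of $\sO_X(-rK_X)$; let $r\Delta$ be its divisor. Then the log discrepancy of $E$ with respect to $(X,\Delta)$ is
\[
 A_{X,\Delta}(E)=a_n(E)-\tfrac1r\ord_E(\im\varphi).
\]
In particular, if $rK_X$ is Cartier, then $z_r(E)=a_n(E)-A_X(E)$.
\end{enumerate}
\end{lem}

\begin{proof}
Clearly $\fn_r$ is trivial at smooth points. If it is trivial at $x$, then some $\varphi$ is surjective near $x$. So the $r$-th power of the fractional ideal $\Omega^n_X/\text{torsion}$ is invertible near $x$, and hence so is this fractional ideal. Its blow-up is the Nash blow-up of $X$, so $X$ is smooth at $x$ by Nobile's theorem \cite{Nob75}. This proves (i).

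Embed $X$ locally in a smooth variety $A$, with codimension $c$. If $f_1,\dots,f_c$ vanish on $X$, then $\eta\mapsto df_1\wedge\dots\wedge df_c\wedge\eta$ defines a homomorphism $\Omega^n_X\to\omega_A|_X\simeq\sO_X$. Its image is generated by the maximal minors of the Jacobian matrix of the $f_i$. This proves (ii).

Over $K$, the map $\varphi$ is division by a rational $r$-canonical form $\sigma$, which generates $\sO_X(r(K_X+\Delta))$. The order of $\sigma$ with respect to the lattice $(\Lambda_E^n)^{\otimes r}$ is $rA_{X,\Delta}(E)$. As $M_E^n=t^{a_n(E)}\Lambda^n_E$, we get (iii).
\end{proof}

\begin{defn}\label{def:main}
Let $m\in\bN$. A normal variety $X$ is \emph{$m$-log canonical} if there is an $r\ge1$ such that
\begin{equation}\label{eq:main}
 a_{n-m}(E)\ge(m+1)\,z_r(E)
\end{equation}
for every prime divisor $E$ over $X$ whose center is contained in $\Sing X$. It is \emph{$m$-log terminal} if there is an $r$ for which all these inequalities are strict.
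\end{defn}

We may always replace $r$ by a multiple, so both conditions are local on $X$. By Lemma~\ref{lem:nash}\ref{n:disc} they agree with the ones in the introduction if $X$ is $\bQ$-Gorenstein.

\begin{lem}\label{lem:mono}
If $m\ge1$ and $X$ is $m$-log canonical, then it is $(m-1)$-log terminal, with the same $r$. If moreover $m\ge n$, then $X$ is smooth.
\end{lem}

\begin{proof}
If the center of $E$ lies in $\Sing X$, then $z_r(E)>0$ by Lemma~\ref{lem:nash}\ref{n:sing}. Hence $a_{n-m+1}(E)\ge a_{n-m}(E)>m\,z_r(E)>0$.
\end{proof}

\subsection{Equivalent characterization}

\begin{notation}\label{not:res}
Let $X$ be normal and fix $r$. By a \emph{Nash resolution} we mean a projective resolution $\pi\colon Y\to X$ such that $\pi$ is an isomorphism over the smooth locus $X_{\rm reg}$, the set $\Gamma=\pi^{-1}(\Sing X)$ is an snc divisor, $\pi$ factors through the Nash blow-up, and $\fn_r\sO_Y$ is invertible. Any blow-up of $X$ with center supported in $\Sing X$ is dominated by a Nash resolution.

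On a Nash resolution the image $\hO$ of $\pi^*\Omega^1_X\to\Omega^1_Y$ is locally free of rank $n$. Its stalk at the generic point of a prime divisor $E\subset Y$ is $M_E$. Let $L$ be a divisor with $\sO_Y(L)\simeq\det\hO$, and define a $\bQ$-divisor $Z$ by $\fn_r\sO_Y=\sO_Y(-rZ)$. Thus $Z=\sum_{E\subseteq\Gamma}z_r(E)E$.
\end{notation}

\begin{lem}\label{lem:one}
If \eqref{eq:main} holds, respectively holds strictly, for the components of $\Gamma$ on one Nash resolution, then it does so for all divisors with center in $\Sing X$.
\end{lem}

\begin{proof}
We may assume $\Gamma\neq\emptyset$, and then $m<n$. Put $G=\sum_{E\subseteq\Gamma}a_{n-m}(E)E$. Then $\bigwedge^{n-m}\hO\subseteq\Omega_Y^{n-m}(\log\Gamma)(-G)$, because this holds in codimension one. Let $F$ be a divisor with center in $\Sing X$. Logarithmic forms along $\Gamma$ pull back to logarithmic forms along $F$, so
\[
 a_{n-m}(F)-(m+1)z_r(F)\ \ge\ \ord_F\bigl(G-(m+1)Z\bigr).
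\]
The divisor $G-(m+1)Z$ is effective. In the strict case its support is $\Gamma$, which contains the center of $F$ on $Y$.
\end{proof}

For the Jacobian ideal in place of $\fn_r$, the next observation underlies the local vanishing theorem of \cite{EIM11}.

\begin{lem}\label{lem:nef}
If $X$ is affine, then $\hO$ and $\sO_Y(-r(Z+L))$ are globally generated.
\end{lem}

\begin{proof}
The first sheaf is a quotient of $\pi^*\Omega^1_X$. Each $\varphi\colon(\Omega^n_X)^{\otimes r}\to\sO_X$ induces a homomorphism $\sO_Y(rL)\to\sO_Y$ with image $(\im\varphi)\sO_Y$, and these images generate $\sO_Y(-rZ)$.
\end{proof}

\begin{prop}\label{prop:zero}
A normal variety $X$ is $0$-log canonical, respectively $0$-log terminal, if and only if locally there is an effective $\bQ$-divisor $\Delta$ such that $(X,\Delta)$ is log canonical, respectively klt.
\end{prop}

\begin{proof}
Given $\Delta$, we may shrink $X$ so that $r(K_X+\Delta)\sim0$. Then $a_n(E)-z_r(E)\ge A_{X,\Delta}(E)$ by Lemma~\ref{lem:nash}\ref{n:disc}. Conversely, let $X$ be affine and $r\ge2$, and take for $\varphi$ a general linear combination of generators of $\sO_X(-rK_X)$. Then $A_{X,\Delta}(E)=a_n(E)-z_r(E)$ for the components $E$ of $\Gamma$. By the proof of Lemma~\ref{lem:nef}, the strict transform of $r\Delta$ is a general member of a basepoint-free linear system. So $\pi$ is a log resolution of $(X,\Delta)$, and the coefficients of $\Delta$ are $1/r<1$.
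\end{proof}

\subsection{Examples}

\begin{example}\label{ex:cones}
Let $X$ be the affine cone over a projective variety $V$. Assume that $X$ is normal, singular and $\bQ$-Gorenstein, and write $-K_V\sim_\bQ\iota H$, where $H$ is the hyperplane class. Let $E$ be the exceptional divisor of the blow-up of the vertex. If $x_i$ are linear coordinates with $x_0\ne0$ on $X$, then the forms $dx_i/x_0$ generate $\Lambda_E$. Hence $e_1=\dots=e_n=1$. Since $A_X(E)=\iota$, the inequality \eqref{eq:main} for $E$ (and $r$ divisible enough) reads $n-m\ge(m+1)(n-\iota)$, that is,
\begin{equation}\label{eq:cone}
 (m+1)\,\iota\ \ge\ m\,(n+1).
\end{equation}
If $V$ is smooth, then the blow-up of the vertex is a Nash resolution, with $\hO=\Omega^1_Y(\log E)(-E)$. So $X$ is $m$-log canonical if and only if \eqref{eq:cone} holds, and $m$-log terminal if and only if it holds strictly.
\begin{enumerate}
\item If $V\subset\bP^n$ is a smooth hypersurface of degree $d$, then \eqref{eq:cone} becomes $(n+1)/d\ge m+1$. The left hand side is the minimal exponent of $X$. By \cite{MOPW23,JKSY22,FL24,MP25}, the inequality holds exactly when $X$ is $m$-Du~Bois, and is strict exactly when $X$ is $m$-rational.
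\item The cone over the Segre variety $\bP^a\times\bP^a$ is $1$-log canonical, with equality in \eqref{eq:cone}. It is not pre-$1$-rational, cf.~\cite{KPR26}. So Theorem~\ref{thm:intro}(i) is sharp for non-lci singularities as well.
\item The cones over the spinor variety in $\bP^{15}$ ($n=11$, $\iota=8$) and over the Cayley plane in $\bP^{26}$ ($n=17$, $\iota=12$) are $2$-log canonical.
\item The quotient $\bC^n/\{\pm1\}$, $n\ge2$, has $\iota=n/2$ and is not $1$-log canonical, although it is pre-$m$-rational for every $m$.
\end{enumerate}
\end{example}

\section{The Nash bundle}\label{sec:nash}

In this section $X$ is a normal variety of dimension $n$ and we use Notation~\ref{not:res}. For $0\le p\le n$ put
\[
 \sF^p=\sHom_Y\Bigl(\textstyle\bigwedge^{n-p}\hO,\ \omega_Y\bigl(-\lfloor(p+1)Z\rfloor\bigr)\Bigr).
\]
This is a locally free sheaf. We regard it as a sheaf of rational $p$-forms, by letting $\theta\in\Omega^p_K$ act as $\eta\mapsto\theta\wedge\eta$. Outside $\Gamma$ it equals $\Omega^p_Y$, so $\pi_*\sF^p\subseteq\Omega^{[p]}_X$.

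The following is a relative form of Demailly's vanishing theorem for tensor powers \cite{Dem88}; see also \cite{Man97}. The passage to a product of projective bundles is a standard device, cf.~\cite[\S7.3]{Laz04}.

\begin{prop}\label{prop:van}
$R^q\pi_*\sF^p=0$ for all $q>0$.
\end{prop}

\begin{proof}
We may assume that $X$ is affine. Let $g\colon W\to Y$ be the fiber product of $p$ copies of $\bP(\hO)$ over $Y$, and let $H$ be the sum of the $p$ tautological classes. Then $K_W=g^*(K_Y+pL)-nH$. Consider the divisor
\[
 B=H+g^*\bigl(K_Y-L-\lfloor(p+1)Z\rfloor\bigr).
\]
We have
\[
 B=K_W+g^*\{(p+1)Z\}+\bigl[(n+1)H+(p+1)\,g^*(-Z-L)\bigr].
\]
The term in square brackets is nef over $X$ by Lemma~\ref{lem:nef}. It is big over $X$, since it is ample on the generic fiber of $W\to X$. The divisor $g^*\{(p+1)Z\}$ has snc support and coefficients in $[0,1)$. The relative Kawamata--Viehweg theorem \cite[Thm.~1-2-3]{KMM87} therefore gives $R^q(\pi\circ g)_*\sO_W(B)=0$ for $q>0$. On the other hand,
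\[
 Rg_*\sO_W(B)\simeq\hO^{\otimes p}\otimes\omega_Y\bigl(-L-\lfloor(p+1)Z\rfloor\bigr).
\]
The dual of $\bigwedge^{n-p}\hO$ is $\bigwedge^p\hO\otimes\sO_Y(-L)$, so $\sF^p$ is a direct summand of this sheaf.
\end{proof}

Next we determine which forms lie in $\sF^p$. As $\sF^p$ is locally free, a regular form on an open subset of $Y$ is a section of $\sF^p$ as soon as it is one at the generic points of $\Gamma$.

\begin{lem}\label{lem:contain}
Let $E$ be a component of $\Gamma$, with $\xi$ and $t$ as in Notation~\ref{not:lattices}.
\begin{enumerate}
\item\label{c:lt} If $a_{n-p}(E)>(p+1)z_r(E)$, then $\Lambda^p_E\subseteq\sF^p_\xi$.
\item\label{c:lc} If $a_{n-p}(E)\ge(p+1)z_r(E)$ and $p\ge1$, then $t\Lambda^p_E+M^p_E\subseteq\sF^p_\xi$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $b=\lfloor(p+1)z_r(E)\rfloor$. Since $\omega_{Y,\xi}=t\Lambda^n_E$, a form $\theta$ lies in $\sF^p_\xi$ if and only if $\theta\wedge M_E^{n-p}\subseteq t^{b+1}\Lambda^n_E$. We have $\Lambda_E^p\wedge M_E^{n-p}\subseteq t^{a_{n-p}(E)}\Lambda^n_E$. In (i), $a_{n-p}(E)\ge b+1$, which proves the claim. In (ii), $a_{n-p}(E)\ge b$, which takes care of $t\Lambda^p_E$. Finally, $M^p_E\wedge M^{n-p}_E=t^{a_n(E)}\Lambda_E^n$, and for $p\ge1$ we have $a_n(E)\ge a_{n-p}(E)+e_n\ge b+1$.
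\end{proof}

\begin{lem}\label{lem:hforms}
In Notation~\ref{not:lattices}, the pull-back of any $\theta\in\wO^p_{X,x}$ lies in $t\Lambda^p_E+M^p_E$.
\end{lem}

\begin{proof}
Shrink $X$ so that the closure $C$ of $x$ is smooth. The restriction of $\theta$ to $C$ lies in $\Omega^p_{C,x}$, so it lifts to a K\"ahler form $\theta'\in\Omega^p_{X,x}$. The pull-back of $\theta'$ lies in $M^p_E$. The pull-back of $\theta-\theta'$ is a regular form at $\xi$, and its restriction to $E$ is zero because $E\to X$ factors through $C$. The kernel of $\Omega^p_{Y,\xi}\to\Omega^p_{E,\xi}$ is $t\Lambda^p_E$.
\end{proof}

\section{Du~Bois complexes and blow-ups}\label{sec:blowups}

\begin{notation}\label{not:mod}
Let $X$ be an irreducible variety, $\Sigma\subsetneq X$ a closed subset and $U=X\setminus\Sigma$. Fix $p\in\bN$ and assume that
\[
 h^q(\Om^p_U)=0\qquad\text{for all }q>0.
\]
In this section a \emph{modification} is the blow-up of an ideal whose zero set lies over $\Sigma$. Compositions of modifications are modifications, any two modifications are dominated by a third, and a modification of an open subset extends to one of the whole variety. The preimage of $\Sigma$ in a variety $V$ over $X$ is denoted by $\Sigma_V$. We abbreviate $\bH^q(V,\Om^p_{V,D})$ to $\bH^q(V,D)$. If $V$ is affine, this is the module of sections of $h^q(\Om^p_{V,D})$.
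\end{notation}

We will show that modifications kill the higher cohomology sheaves of $\Om^p_{X,\Sigma}$, working with one valuation at a time. This was suggested by Temkin's description of relative Riemann--Zariski spaces \cite{Tem11} and by Milnor excision for cdh sheaves \cite{EHIK21}, but neither is needed in the proof. The first step is that torsion dies on a suitable affine blow-up.

\begin{lem}\label{lem:divide}
Let $V=\Spec R$ be an irreducible variety, $0\ne t\in R$, $\fp\subseteq R$ an ideal, and $D\subseteq V$ the zero set of $t\fp$. Put $V_k=\Spec R[\fp/t^k]$ and let $D_k\subseteq V_k$ be the preimage of $D$. If $s\in\bH^q(V,D)$ is killed by a power of $t$, then its pull-back to $\bH^q(V_k,D_k)$ is zero for $k\gg0$.
\end{lem}

\begin{proof}
Say $t^js=0$. Choose a proper hypercover $W_\bullet\to V$ with smooth terms such that, on each connected component $W_\alpha$, the preimage $D_\alpha$ of $D$ is either all of $W_\alpha$ or a possibly empty snc divisor \cite[\S6.2]{Del74}. Let $\sG$ be the sheaf on $W_\bullet$ that is zero on the components of the first kind and $\Omega^p_{W_\alpha}(\log D_\alpha)(-D_\alpha)$ on the others. By Proposition~\ref{prop:facts}\ref{f:snc},\ref{f:desc} we have $\bH^q(V,D)=H^q(W_\bullet,\sG)$. This group depends only on the terms of simplicial degree at most $q+1$, and we only consider those. Choose $N$ such that $\sO_{W_\alpha}(-ND_\alpha)\subseteq t\fp\,\sO_{W_\alpha}$ on each of the finitely many components of the second kind.

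Let $k\ge N(j+1)$. Choose a hypercover $W'_\bullet\to V_k$ with the same properties relative to $D_k$ that dominates $W_\bullet\times_VV_k$, and let $\sG'$ be the corresponding sheaf. Let $f\colon W'_\beta\to W_\alpha$ be the induced morphism on a component of the second kind. Then $W_\alpha$ is of the second kind too, and $f^*D_\alpha$ is an effective divisor with support $D'_\beta$. As $t\fp\subseteq(t^{k+1})$ on $V_k$, we have $Nf^*D_\alpha\ge(k+1)\dv(t)$. Hence $f^*D_\alpha\ge(j+1)\dv(t)$, and therefore
\[
 f^*D_\alpha\ \ge\ D'_\beta+j\dv(t).
\]
Logarithmic forms pull back to logarithmic forms, so the pull-back map sends $\sG$ into $t^j\sG'$. Multiplication by $t$ is injective on $\sG'$. Consequently the pull-back map equals $t^j\psi$ for a unique $R$-linear map $\psi$, and $\psi$ commutes with the face maps. So $\psi$ induces an $R$-linear map $\bH^q(V,D)\to\bH^q(V_k,D_k)$, and the pull-back of $s$ is $t^j\psi(s)=\psi(t^js)=0$.
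\end{proof}

\begin{prop}\label{prop:kill}
In Notation~\ref{not:mod} there is a modification $\sigma\colon X'\to X$ such that
\[
 \sigma^*h^q(\Om^p_{X,\Sigma})\longrightarrow h^q(\Om^p_{X',\Sigma_{X'}})
\]
is zero for all $q>0$.
\end{prop}

\begin{proof}
The sheaves $h^q(\Om^p_{X,\Sigma})$ are coherent and almost all zero. So it suffices to kill a single class $s\in\bH^q(V,\Sigma_V)$, where $V=\Spec R$ is an affine open subset of $X$ and $q>0$. We claim that for every valuation ring $\sO_v$ of the function field containing $R$ there is a modification of $V$ on which $s$ vanishes near the center of $v$. This is enough. Indeed, the space of these valuation rings is quasi-compact and the center depends continuously on $v$, so finitely many modifications suffice. On a modification dominating all of them every point is the center of some $v$, so $s$ vanishes near every point.

Fix $v$. We are free to replace $V$ by an affine neighborhood of the center of $v$ on a modification of $V$, and $s$ by its pull-back. After blowing up $\Sigma_V$, we may assume that $\Sigma_V$ is the zero set of some $t\in R$. If $v(t)=0$, then the center of $v$ lies in $U$ and there is nothing to prove. Otherwise $\bigcap_kt^k\sO_v$ is a prime ideal of $\sO_v$ that does not contain $t$. On each of the successive charts $V=\Spec R$ put
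\[
 \fp=R\cap\bigcap_kt^k\sO_v,\qquad C=\Spec R/\fp.
\]
The generic point of $C$ lies in $U$. So when we pass to a new chart, $C$ is replaced by an open subset of its strict transform.

\smallskip\noindent\emph{Step 1: We may assume that $C$ is smooth and that $\Sigma_C$ is an snc divisor.}
Choose $b\in R\setminus\fp$ such that $C$ is smooth where $b\ne0$. Since $b\notin\fp$, we have $t^k/b\in\sO_v$ for some $k\ge1$. Pass to the chart $R[t^k/b]$ of the blow-up of $(b,t^k)$. There $b$ is invertible wherever $t$ is, so now $C\setminus\Sigma_C$ is smooth. Next choose a log resolution of $(C,\Sigma_C)$ that is the blow-up of an ideal of $R/\fp$ with zero set in $\Sigma_C$, and let $\fb\subseteq R$ be the preimage of this ideal. The blow-up of $\fb$ is a modification of $V$, and the strict transform of $C$ is the chosen resolution.

\smallskip\noindent\emph{Step 2: The class $s$ lifts to a $t$-power torsion class $s'\in\bH^q(V,D)$, where $D=\Sigma_V\cup C$.}
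As $C$ is affine, $\bH^q(C,\Sigma_C)=0$ by Step~1 and Proposition~\ref{prop:facts}\ref{f:snc}. So a lift $s'$ exists by Proposition~\ref{prop:facts}\ref{f:triple}. Where $t\ne0$ we have $D=C$, and $\Om^p_V\to\Om^p_D$ is the map of sheaves $\wO^p_V\to\Omega^p_C$. This is surjective, because it is already surjective on K\"ahler forms. Hence $h^q(\Om^p_{V,D})$ is supported on $\{t=0\}$, and $s'$ is killed by a power of $t$.

\smallskip\noindent\emph{Step 3: Conclusion.}
By the definition of $\fp$, the ring $R[\fp/t^k]$ is contained in $\sO_v$ for every $k$. Its spectrum $V_k$ is a chart of the blow-up of $\fp+(t^k)$, which is a modification for $k\ge1$. By Lemma~\ref{lem:divide}, $s'$ pulls back to zero in $\bH^q(V_k,D_k)$ for $k\gg0$. Hence $s$ pulls back to zero in $\bH^q(V_k,\Sigma_{V_k})$.
\end{proof}

\begin{thm}\label{thm:summand}
In Notation~\ref{not:mod} there is a modification $\rho\colon X'\to X$ such that the natural morphism
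\[
 R\rho_*\wO^p_{X',\Sigma_{X'}}\longrightarrow R\rho_*\Om^p_{X',\Sigma_{X'}}\simeq\Om^p_{X,\Sigma}
\]
has a right inverse.
\end{thm}

\begin{proof}
For a modification $\rho\colon X'\to X$ write $\K'=\Om^p_{X',\Sigma_{X'}}$. We show by descending induction on $b\ge0$ that $R\rho_*\tau_{\le b}\K'\to R\rho_*\K'$ has a right inverse for a suitable $\rho$. For $b\gg0$ take $X'=X$.

Suppose that $\rho$ works for some $b>0$. Let $\sigma\colon X''\to X'$ be given by Proposition~\ref{prop:kill}, applied to $(X',\Sigma_{X'})$. The complex $L\sigma^*\tau_{\le b}\K'$ has no cohomology above degree $b$, and its $b$-th cohomology sheaf is $\sigma^*h^b(\K')$. The natural morphism $L\sigma^*\tau_{\le b}\K'\to\K''$ is zero on $h^b$, so it factors through $\tau_{\le b-1}\K''$. By adjunction, the morphism $\tau_{\le b}\K'\to\K'\simeq R\sigma_*\K''$ factors through $R\sigma_*\tau_{\le b-1}\K''$. Applying $R\rho_*$ shows that $\rho\circ\sigma$ works for $b-1$.
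\end{proof}

\begin{cor}\label{cor:criterion}
Let $X$ be an irreducible pre-$(m-1)$-Du~Bois variety. Then $X$ is pre-$m$-Du~Bois if and only if the following holds. For every affine open $V\subseteq X$, every smooth closed subset $\Sigma\subseteq\Sing V$ and every blow-up $V'\to V$ with center supported in $\Sigma$, the restriction map
\begin{equation}\label{eq:res}
 H^q\bigl(V',\wO^m_{V',\Sigma_{V'}}\bigr)\longrightarrow H^q\bigl(V\setminus\Sigma,\wO^m_V\bigr)
\end{equation}
is zero for all $q>0$.
\end{cor}

\begin{proof}
If $X$ is pre-$m$-Du~Bois, then by Proposition~\ref{prop:facts}\ref{f:exc} the map \eqref{eq:res} factors through $\bH^q(V,\Om^m_V)=0$.

Conversely, suppose that the condition holds and that $X$ is not pre-$m$-Du~Bois. Let $x$ be a generic point of the support of $\bigoplus_{q>0}h^q(\Om^m_X)$. Choose an affine neighborhood $V$ of $x$ on which this support is a smooth irreducible set $\Sigma$. Then $\Sigma\subseteq\Sing V$. Put $U=V\setminus\Sigma$ and let $q>0$. By Theorem~\ref{thm:summand} and the vanishing of \eqref{eq:res}, the composition
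\[
 \bH^q(V,\Om^m_{V,\Sigma})\longrightarrow\bH^q(V,\Om^m_V)\longrightarrow\bH^q(U,\Om^m_U)
\]
is zero. The first map is surjective, since $H^q(\Sigma,\Omega^m_\Sigma)=0$. So the second map is zero, and $\bH^q_\Sigma(V,\Om^m_V)\to\bH^q(V,\Om^m_V)$ is surjective. Localizing at $x$ and using Theorem~\ref{thm:inj}, we find that
\[
 H^q_x(\wO^m_X)\longrightarrow\bH^q_x(\Om^m_X)\longrightarrow h^q(\Om^m_X)_x
\]
is surjective. But this composition factors through $h^q(\wO^m_X)_x=0$. Thus $h^q(\Om^m_X)_x=0$ for all $q>0$, contrary to the choice of $x$.
\end{proof}

\section{The codimension of the singular locus}\label{sec:codim}

The definitions of $m$-Du~Bois and $m$-rational singularities include a bound on the codimension of the singular locus. This bound also follows from \eqref{eq:main}, applied to a well-chosen divisor.

\begin{prop}\label{prop:codim}
Let $X$ be a normal Cohen--Macaulay variety of dimension $n$, and let $x\in\Sing X$ be a point of codimension $k$. Then there are a prime divisor $E$ over $X$, whose center is the closure of $x$, and an integer $\mu\ge1$ such that
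\[
 e_1=\dots=e_{n-k}=0,\qquad e_{n-k+1}=\dots=e_n=\mu,\qquad z_r(E)\ge\mu\ \text{ for all }r.
\]
\end{prop}

\begin{proof}
Let $(R,\fm)$ be the local ring of $x$. Choose $u_1,\dots,u_{n-k}\in R$ lifting a transcendence basis of $R/\fm$, and $x_1,\dots,x_k$ generating a minimal reduction $\fq$ of $\fm$. Let $P$ be the localization of $\bC(u)[x_1,\dots,x_k]$ at the origin. Then $R$ is quasi-finite over $P$. By Zariski's main theorem, $R$ is the localization at a maximal ideal $\fm_S$ of the integral closure $S$ of $P$ in $K$. As $R$ is Cohen--Macaulay, $\widehat R$ is a free $\widehat P$-module. Let $w$ be the order valuation of $P$.

Since $R$ is not regular, $\fq\ne\fm$. Choose $y\in S$ that lies in $\fm\setminus\fq$ and in the $\ell$-th power of every maximal ideal of $S$ other than $\fm_S$, where $\ell$ is specified below. Then $y$ is part of a $\widehat P$-basis of $\widehat R$, and $\widehat R$ is a direct factor of $S\otimes_P\widehat P$. Hence some $P$-linear map $S\to P$ sends $y$ to a unit. In other words, there is an element $h$ of the inverse different of $S$ over $P$ such that $\Tr(hy)$ is a unit. It follows that $v(hy)\le0$ for some extension $v$ of $w$ to $K$. There are finitely many such extensions and each is bounded below on the inverse different. So if $\ell$ is large enough, then $v$ must be centered at $\fm_S$.

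Normalize $v$ so that $v=\ord_E$ for a prime divisor $E$ over $X$, and let $\mu=v(x_1)=\dots=v(x_k)$. Then $v(\fm)=\mu$, because $\fq$ is a reduction of $\fm$. Therefore
\[
 v(h)\le-v(y)\le-\mu.
\]

The forms $du_j$ and $dx_i/x_1$ are a basis of the logarithmic lattice of $w$. As the characteristic is zero, they are also a basis of $\Lambda_E$. Every $g\in R$ satisfies a separable equation over $\bC(u)$ modulo $\fm$, so $dg$ is an $R$-linear combination of the $du_j$ and of an element of $d\fm\subseteq t^\mu\Lambda_E$. Consequently the $du_j$ and the $dx_i$ form a basis of $M_E$. This gives the values of the $e_i$, and it shows that $\eta=du_1\wedge\dots\wedge du_{n-k}\wedge dx_1\wedge\dots\wedge dx_k$ generates $M^n_E$.

As $h$ lies in the inverse different, $h\eta$ is a section of $\omega_X$ at $x$. So for every local homomorphism $\varphi\colon(\Omega^n_X)^{\otimes r}\to\sO_X$ the function $h^r\varphi(\eta^{\otimes r})$ is regular in codimension one, and hence lies in $R$. Thus $\ord_E(\im\varphi)=v(\varphi(\eta^{\otimes r}))\ge-r\,v(h)\ge r\mu$.
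\end{proof}

\begin{cor}\label{cor:codim}
Let $X$ be normal and Cohen--Macaulay. If $X$ is $m$-log canonical, then $\codim_X\Sing X\ge2m+1$. If it is $m$-log terminal, then $\codim_X\Sing X\ge2m+2$.
\end{cor}

\begin{proof}
For the divisor of Proposition~\ref{prop:codim}, \eqref{eq:main} gives $\max(k-m,0)\,\mu\ge(m+1)\mu$, with strict inequality in the second case.
\end{proof}

\section{The main theorem}\label{sec:main}

\begin{thm}\label{thm:main}
Let $X$ be a normal variety and $m\in\bN$.
\begin{enumerate}
\item If $X$ is $m$-log terminal, then it has $m$-rational singularities.
\item If $X$ is $m$-log canonical, then it has $m$-Du~Bois singularities.
\end{enumerate}
\end{thm}

\begin{proof}
We may assume that $X$ is singular, so that $m<n=\dim X$ by Lemma~\ref{lem:mono}. Fix $r$ as in Definition~\ref{def:main}.

(i) Let $\pi\colon Y\to X$ be a Nash resolution and let $p\le m$. By Lemma~\ref{lem:mono}, $X$ is $p$-log terminal, so $\Omega^p_Y(\log\Gamma)\subseteq\sF^p$ by Lemma~\ref{lem:contain}\ref{c:lt}. By Proposition~\ref{prop:van} we obtain a morphism
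\begin{equation}\label{eq:retract}
 R\pi_*\Omega^p_Y(\log\Gamma)\longrightarrow R\pi_*\sF^p\simeq\pi_*\sF^p\subseteq\Omega^{[p]}_X
\end{equation}
which is the identity on $X_{\rm reg}$. For $p=0$ it is a left inverse of $\sO_X\to R\pi_*\sO_Y$. So $X$ has rational singularities by Theorem~\ref{thm:quoted}\ref{q:split}.

Dualizing the morphism $R\pi_*\Omega^{n-p}_Y(\log\Gamma)(-\Gamma)\simeq\Om^{n-p}_{X,\Sing X}\to\Om^{n-p}_X$ gives a morphism $\Irr^p_X\to R\pi_*\Omega^p_Y(\log\Gamma)$. Together with \eqref{eq:retract} it yields morphisms
\[
 h^0(\Irr^p_X)\longrightarrow\Irr^p_X\longrightarrow\Omega^{[p]}_X
\]
whose composition is an isomorphism on $X_{\rm reg}$. Both ends are reflexive by Theorem~\ref{thm:quoted}\ref{q:refl}, so the composition is an isomorphism. Hence $X$ is pre-$m$-rational by Theorem~\ref{thm:quoted}\ref{q:klv}. Rational singularities are Cohen--Macaulay, so $X$ is $m$-rational by Corollary~\ref{cor:codim}.

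(ii) For $m=0$ this follows from Proposition~\ref{prop:zero} and the fact that the underlying variety of a log canonical pair is Du~Bois \cite[Thm.~1.4]{KK10}. Let $m\ge1$. By Lemma~\ref{lem:mono} and (i), $X$ is $(m-1)$-rational. In particular it has rational singularities, it is pre-$(m-1)$-Du~Bois, and $\wO^p_X\simeq\Omega_X^{[p]}$ for all $p$, by Theorem~\ref{thm:quoted}. By Corollary~\ref{cor:codim}, $\codim_X\Sing X\ge2m+1$. It remains to verify the condition of Corollary~\ref{cor:criterion}.

So let $X$ be affine, let $\Sigma\subseteq\Sing X$ be closed, put $U=X\setminus\Sigma$, and let $X'\to X$ be a blow-up with center supported in $\Sigma$. Choose a Nash resolution $\pi\colon Y\to X$ that factors through a morphism $\tau\colon Y\to X'$. We claim that pull-back defines a map
\begin{equation}\label{eq:pull}
 \wO^m_{X',\Sigma_{X'}}\longrightarrow\tau_*\sF^m.
\end{equation}
Let $\theta$ be a local section of the source. Then $\tau^*\theta$ is a regular $m$-form, and we need to examine it at the generic point of a component $E$ of $\Gamma$. If $\pi(E)\subseteq\Sigma$, then $E\to X'$ factors through $\Sigma_{X'}$. So $\tau^*\theta$ restricts to zero on $E$, that is, it lies in $t\Lambda^m_E$. If $\pi(E)\not\subseteq\Sigma$, then the generic point of $E$ lies over $U$, where $X'=X$. So $\tau^*\theta\in t\Lambda^m_E+M^m_E$ by Lemma~\ref{lem:hforms}. In both cases Lemma~\ref{lem:contain}\ref{c:lc} applies, and the claim follows.

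Over $U$, the map \eqref{eq:pull} shows that $\Omega^{[m]}_U\subseteq\pi_*\sF^m|_U$, so these two sheaves are equal. By Proposition~\ref{prop:van}, the bottom arrow of the commutative diagram
\[
 \xymatrix{
 H^q\bigl(X',\wO^m_{X',\Sigma_{X'}}\bigr)\ar[r]\ar[d] & H^q(Y,\sF^m)\ar[d]\\
 H^q\bigl(U,\wO^m_U\bigr)\ar[r]^-{\simeq} & H^q\bigl(\pi^{-1}U,\sF^m\bigr)}
\]
is therefore an isomorphism. As $X$ is affine, the same proposition gives $H^q(Y,\sF^m)=0$ for $q>0$. So the left vertical arrow is zero, and $X$ is pre-$m$-Du~Bois by Corollary~\ref{cor:criterion}.
\end{proof}

\section{Applications}\label{sec:app}

We first relate \eqref{eq:main} to a log canonical threshold on an ambient space.

\begin{thm}\label{thm:lct}
Let $X$ be an irreducible subvariety of codimension $c$ of a smooth variety $A$, let $\fa\subseteq\sO_A$ be the preimage of $\Jac_X^2$, and let $m\ge1$. If $\lct(\fa)\ge c+m$, then $X$ is normal and $m$-log canonical, and hence $m$-Du~Bois. If $\lct(\fa)>c+m$, then $X$ is $m$-log terminal, and hence $m$-rational.
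\end{thm}

\begin{proof}
We may assume that $X$ is singular. Let $n=\dim X$ and $\lambda=\lct(\fa)-c$. Let $E$ be a divisor with center in $\Sing X$, lying on a smooth model $\pi\colon Y\to X$, and put $j=\ord_E(\Jac_X)\ge1$. We claim that
\begin{equation}\label{eq:min}
 \sum_{i=1}^n\min(e_i,j)\ \ge\ (2\lambda+1)\,j.
\end{equation}
Let $J_\ell(A)$ denote the space of $\ell$-jets of $A$, and let $T\subseteq J_{2j-1}(A)$ be the set of jets along which $\fa$ vanishes modulo $s^{2j}$, where $s$ is the parameter of the jets. By Musta\c t\u a's formula for the log canonical threshold \cite{Mus02}, $\codim T\ge2j\lct(\fa)$. Equivalently, $\dim T\le2j(n-\lambda)$.

To bound $\dim T$ from below, choose analytic coordinates $y_1,\dots,y_n$ at a general point of $E$, with $E=\{y_1=0\}$. Consider the arcs with $y_1=s\,b_1(s)$ and $y_i=b_i(s)$ for $i>1$, where the $b_i$ are polynomials of degree less than $2j$ and $b_1(0)\ne0$. Let $\gamma_b$ be their images in $X$. The differential of the map $b\mapsto\gamma_b\bmod s^j\in J_{j-1}(A)$ has the same image as the reduction modulo $s^j$ of $T_Y(-\log E)\to\pi^*T_A$, pulled back along the arc. The elementary divisors of this pull-back are the $s^{e_i}$. So the image of the map has dimension at least
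\[
 \sum_i\max(j-e_i,0)=nj-\sum_i\min(e_i,j).
\]

Along $\gamma_b$, the Jacobian matrix of the equations of $X$, taken in \'etale coordinates on $A$, has rank $c$, and the product of its elementary divisors is $s^j$. So its kernel on $(\bC[s]/s^j)^{n+c}$ has dimension $nj+j$. For $\zeta$ in this kernel, the jet $\gamma_b+s^j\zeta$ satisfies the equations of $X$ modulo $s^{2j}$, by Taylor's formula. The Jacobian ideal vanishes on it modulo $s^j$. So it lies in $T$, over $\gamma_b\bmod s^j$. It follows that $\dim T\ge(2n+1)j-\sum_i\min(e_i,j)$, which proves \eqref{eq:min}.

By \eqref{eq:min}, $a_n(E)>\ord_E(\Jac_X)$. The same holds trivially for divisors whose center is not contained in $\Sing X$. Thus all Jacobian discrepancies $a_n(E)-1-\ord_E(\Jac_X)$ are non-negative, which implies that $X$ is normal \cite[Thm.~7.7]{dFD14}. Finally,
\[
 a_{n-m}(E)\ \ge\ \sum_{i=1}^n\min(e_i,j)-mj\ \ge\ (2\lambda+1-m)\,j,
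\]
and $j\ge z_1(E)$ by Lemma~\ref{lem:nash}\ref{n:jac}. So \eqref{eq:main} holds with $r=1$ if $\lambda\ge m$, and holds strictly if $\lambda>m$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{rem}\label{rem:compare}
For the cone over a smooth hypersurface of degree $d$ in $\bP^n$, \eqref{eq:min} shows that the hypothesis of Theorem~\ref{thm:lct} forces $n\ge(2m+1)(d-1)$. Theorem~\ref{thm:main} only needs $n\ge(m+1)d-1$, which is a strictly weaker condition for $d\ge3$.
\end{rem}

\begin{cor}\label{cor:pf}
\leavevmode
\begin{enumerate}
\item The variety of skew-symmetric $N\times N$ matrices of rank at most $2k$ is $1$-log terminal, and hence has $1$-rational singularities.
\item The variety of $N\times N$ matrices of rank at most $k$ is $1$-log canonical, and hence has $1$-Du~Bois singularities.
\end{enumerate}
\end{cor}

\begin{proof}
Denote the variety by $X_{N,k}$, and let $\epsilon=2$ in case (i) and $\epsilon=1$ in case (ii). We may assume that it is singular, and then $\Sing X_{N,k}=X_{N,k-1}$. It is a normal Gorenstein cone with $\iota=kN$; see \cite{BH92} and \cite[\S7.3]{BH93}. Its dimension is $n=k(2N-2k-1)$ in case (i) and $n=k(2N-k)$ in case (ii). So $2\iota-(n+1)$ equals $2k^2+k-1>0$, respectively $k^2-1\ge0$. By Example~\ref{ex:cones}, the required inequality holds for the exceptional divisor of the blow-up of the vertex.

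Blow up, in turn, the strict transforms of $X_{N,0},\dots,X_{N,k-1}$. After the first blow-up, row and column operations locally identify the variety with the product of $X_{N-\epsilon,k-1}$ and a smooth variety, and the exceptional divisor is cut out by a coordinate on the smooth factor. By induction, the result is a resolution with snc exceptional divisor $E_0+\dots+E_{k-1}$, on which the kernel and the image of the matrix extend to subbundles. The tangent space of $X_{N,k}$ at a smooth point is determined by this kernel and image. So the resolution factors through the Nash blow-up, and as $X_{N,k}$ is Gorenstein, it is a Nash resolution.

Near a general point of $X_{N,i}$, the variety $X_{N,k}$ is the product of a smooth variety and the cone $X_{N-\epsilon i,k-i}$, and $E_i$ comes from the blow-up of the vertex of this cone. A smooth factor only adds zeros to the list $e_1,\dots,e_n$ and does not change \eqref{eq:main}. So the inequality holds for every $E_i$, and we conclude by Lemma~\ref{lem:one} and Theorem~\ref{thm:main}.
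\end{proof}

In case (ii) equality holds along $E_{k-1}$, whose center is the whole singular locus. For $k\ge2$ this center is itself singular, so this is a situation for which Section~\ref{sec:blowups} is needed.

The criterion can also be applied on a finite cover.

\begin{cor}
Let $Y\to X$ be a finite surjective morphism of normal varieties. If $Y$ is $m$-log canonical, then $X$ is pre-$m$-Du~Bois. If $Y$ is $m$-log terminal, then $X$ is pre-$m$-rational.
\end{cor}

\begin{proof}
Both conclusions hold for $Y$ by Theorem~\ref{thm:main}, and they descend to $X$ by \cite[Cor.~1.4]{Kim25} and \cite[Cor.~B]{KLV25}.
\end{proof}

Finally, we record what Theorem~\ref{thm:main} says about reflexive forms on a projective variety.

\begin{cor}
Let $X$ be an $m$-log canonical projective variety of dimension $n$, let $\sL$ be an ample line bundle on $X$, and let $p\le m$. Then
\[
 \operatorname{Gr}_F^pH^{p+q}(X,\bC)\simeq H^q\bigl(X,\Omega^{[p]}_X\bigr)\ \text{ for all }q,\qquad H^q\bigl(X,\Omega^{[p]}_X\otimes\sL\bigr)=0\ \text{ for }p+q>n.
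\]
If $X$ is $m$-log terminal, then also $H^q(X,\Omega^{[p]}_X\otimes\sL^{-1})=0$ for $p+q<n$.
\end{cor}

\begin{proof}
The first two statements hold for $\Om^p_X$ on any projective variety, by \cite{DB81} and \cite[V.5.1]{GNPP88}, and here $\Om^p_X\simeq\Omega^{[p]}_X$. In the log terminal case $\Omega^{[p]}_X\simeq\Irr^p_X$, so the last group is dual to $\bH^{n-q}(X,\Om^{n-p}_X\otimes\sL)$. This vanishes by the same theorem of \cite{GNPP88}.
\end{proof}

\begin{thebibliography}{MOPW23}

\bibitem[BH92]{BH92} W.~Bruns and J.~Herzog: \emph{On the computation of $a$-invariants}, Manuscripta Math. \textbf{77} (1992), 201--213.

\bibitem[BH93]{BH93} W.~Bruns and J.~Herzog: \emph{Cohen--Macaulay rings}, Cambridge University Press, 1993.

\bibitem[CDMO24]{CDMO24} Q.~Chen, B.~Dirks, M.~Musta\c t\u a, and S.~Olano: \emph{$V$-filtrations and minimal exponents for local complete intersections}, J. Reine Angew. Math. \textbf{811} (2024), 219--256.

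\bibitem[CDO26]{CDO26} Q.~Chen, B.~Dirks, and S.~Olano: \emph{Filtrations on local cohomology and injectivity theorems}, arXiv:2609.16196.

\bibitem[CM25]{CM25} Q.~Chen and M.~Musta\c t\u a: \emph{A birational description of the minimal exponent}, arXiv:2502.07233.

\bibitem[CKM22]{CKM22} R.~Cluckers, J.~Koll\'ar, and M.~Musta\c t\u a: \emph{The log canonical threshold and rational singularities}, arXiv:2202.08425.

\bibitem[dFD14]{dFD14} T.~de~Fernex and R.~Docampo: \emph{Jacobian discrepancies and rational singularities}, J. Eur. Math. Soc. \textbf{16} (2014), 165--199.

\bibitem[dFEI08]{dFEI08} T.~de~Fernex, L.~Ein, and S.~Ishii: \emph{Divisorial valuations via arcs}, Publ. Res. Inst. Math. Sci. \textbf{44} (2008), 425--448.

\bibitem[Del74]{Del74} P.~Deligne: \emph{Th\'eorie de Hodge. III}, Publ. Math. IH\'ES \textbf{44} (1974), 5--77.

\bibitem[Dem88]{Dem88} J.-P.~Demailly: \emph{Vanishing theorems for tensor powers of an ample vector bundle}, Invent. Math. \textbf{91} (1988), 203--220.

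\bibitem[DB81]{DB81} Ph.~Du~Bois: \emph{Complexe de de~Rham filtr\'e d'une vari\'et\'e singuli\`ere}, Bull. Soc. Math. France \textbf{109} (1981), 41--81.

\bibitem[EIM11]{EIM11} L.~Ein, S.~Ishii, and M.~Musta\c t\u a: \emph{Multiplier ideals via Mather discrepancy}, arXiv:1107.2192.

\bibitem[Elk81]{Elk81} R.~Elkik: \emph{Rationalit\'e des singularit\'es canoniques}, Invent. Math. \textbf{64} (1981), 1--6.

\bibitem[EHIK21]{EHIK21} E.~Elmanto, M.~Hoyois, R.~Iwasa, and S.~Kelly: \emph{Cdh descent, cdarc descent, and Milnor excision}, Math. Ann. \textbf{379} (2021), 1011--1045.

\bibitem[FL24]{FL24} R.~Friedman and R.~Laza: \emph{Higher Du~Bois and higher rational singularities}, with an appendix by M.~Saito, Duke Math. J. \textbf{173} (2024), 1839--1881.

\bibitem[GNPP88]{GNPP88} F.~Guill\'en, V.~Navarro~Aznar, P.~Pascual~Gainza, and F.~Puerta: \emph{Hyperr\'esolutions cubiques et descente cohomologique}, Lecture Notes in Math., vol.~1335, Springer, 1988.

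\bibitem[HJ14]{HJ14} A.~Huber and C.~J\"order: \emph{Differential forms in the h-topology}, Algebr. Geom. \textbf{1} (2014), 449--478.

\bibitem[Ish13]{Ish13} S.~Ishii: \emph{Mather discrepancy and the arc spaces}, Ann. Inst. Fourier \textbf{63} (2013), 89--111.

\bibitem[JKSY22]{JKSY22} S.-J.~Jung, I.-K.~Kim, M.~Saito, and Y.~Yoon: \emph{Higher Du~Bois singularities of hypersurfaces}, Proc. Lond. Math. Soc. \textbf{125} (2022), 543--567.

\bibitem[KMM87]{KMM87} Y.~Kawamata, K.~Matsuda, and K.~Matsuki: \emph{Introduction to the minimal model problem}, Adv. Stud. Pure Math. \textbf{10} (1987), 283--360.

\bibitem[KS21]{KS21} S.~Kebekus and C.~Schnell: \emph{Extending holomorphic forms from the regular locus of a complex space to a resolution of singularities}, J. Amer. Math. Soc. \textbf{34} (2021), 315--368.

\bibitem[Kim25]{Kim25} H.~Kim: \emph{Trace for the Du~Bois complex}, arXiv:2507.07350.

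\bibitem[KPR26]{KPR26} H.~Kim, M.~Perlman, and D.~Raychaudhury: \emph{Higher Du~Bois singularities for determinantal varieties}, arXiv:2612.02858.

\bibitem[KK10]{KK10} J.~Koll\'ar and S.~J.~Kov\'acs: \emph{Log canonical singularities are Du~Bois}, J. Amer. Math. Soc. \textbf{23} (2010), 791--813.

\bibitem[Kov00]{Kov00} S.~J.~Kov\'acs: \emph{A characterization of rational singularities}, Duke Math. J. \textbf{102} (2000), 187--191.

\bibitem[Kov25]{Kov25} S.~J.~Kov\'acs: \emph{Complexes of differential forms and singularities: The injectivity theorem}, arXiv preprint, 2025.

\bibitem[KLV25]{KLV25} S.~J.~Kov\'acs, P.~Lank, and S.~Venkatesh: \emph{Simple criteria for higher rational singularities}, arXiv:2507.07351.

\bibitem[Laz04]{Laz04} R.~Lazarsfeld: \emph{Positivity in algebraic geometry. II}, Springer, 2004.

\bibitem[LT81]{LT81} J.~Lipman and B.~Teissier: \emph{Pseudo-rational local rings and a theorem of Brian\c con--Skoda about integral closures of ideals}, Michigan Math. J. \textbf{28} (1981), 97--116.

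\bibitem[Man97]{Man97} L.~Manivel: \emph{Vanishing theorems for ample vector bundles}, Invent. Math. \textbf{127} (1997), 401--416.

\bibitem[Mus02]{Mus02} M.~Musta\c t\u a: \emph{Singularities of pairs via jet schemes}, J. Amer. Math. Soc. \textbf{15} (2002), 599--615.

\bibitem[MOPW23]{MOPW23} M.~Musta\c t\u a, S.~Olano, M.~Popa, and J.~Witaszek: \emph{The Du~Bois complex of a hypersurface and the minimal exponent}, Duke Math. J. \textbf{172} (2023), 1411--1436.

\bibitem[MP20]{MP20} M.~Musta\c t\u a and M.~Popa: \emph{Hodge ideals for $\bQ$-divisors, $V$-filtration, and minimal exponent}, Forum Math. Sigma \textbf{8} (2020), e19.

\bibitem[MP22]{MP22} M.~Musta\c t\u a and M.~Popa: \emph{Hodge filtration on local cohomology, Du~Bois complex and local cohomological dimension}, Forum Math. Pi \textbf{10} (2022), e22.

\bibitem[MP25]{MP25} M.~Musta\c t\u a and M.~Popa: \emph{On $k$-rational and $k$-Du~Bois local complete intersections}, Algebr. Geom. \textbf{12} (2025), 237--261.

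\bibitem[Nin26]{Nin26} H.~Ning: \emph{Deformations, local freeness, and base change for higher Du~Bois singularities}, arXiv:2608.07849.

\bibitem[Nob75]{Nob75} A.~Nobile: \emph{Some properties of the Nash blowing-up}, Pacific J. Math. \textbf{60} (1975), 297--305.

\bibitem[PSV24]{PSV24} M.~Popa, W.~Shen, and A.~D.~Vo: \emph{Injectivity and vanishing for the Du~Bois complexes of isolated singularities}, arXiv:2409.18019.

\bibitem[SVV23]{SVV23} W.~Shen, S.~Venkatesh, and A.~D.~Vo: \emph{On $k$-Du~Bois and $k$-rational singularities}, arXiv:2306.03977.

\bibitem[Tem11]{Tem11} M.~Temkin: \emph{Relative Riemann--Zariski spaces}, Israel J. Math. \textbf{185} (2011), 1--42.

\end{thebibliography}

\end{document}
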